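\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qab}{\mathbb{Q}^{\mathrm{ab}}}
\newcommand{\ks}{k^{\mathrm{sep}}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\kt}{\widetilde{k}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\spn}{\operatorname{sp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{A Characterization of the\\ Multiplicative Groups of Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Multiplicative Groups of Fields}
\institute{}
\maketitle

\begin{abstract}
We determine which abelian groups are multiplicative groups of fields, in every
characteristic and every cardinality, answering a question of Fuchs from 1958.
The only obstructions come from the rank, from roots of unity, and from the
Frobenius map. In particular, the additive group of $3$-adic integers is the
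multiplicative group of a field. This refutes the conjecture of Chebolu and
Lockridge that the multiplicative group of an infinite field is always
decomposable.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Skolem showed in \cite{S47} that the multiplicative group of a number field is
the product of a finite cyclic group and a free abelian group. Equally explicit
descriptions are classical for finite, local, real closed and algebraically
closed fields. In \cite[Problem 69]{F58}, Fuchs asked the converse question:
which abelian groups are multiplicative groups of fields?

The closest earlier result is due to May \cite{M72}. If the torsion subgroup of
$G$ is locally cyclic and has an element of order $2$, then $G\times F$ is the
multiplicative group of a field for some free abelian group $F$. That theorem
leaves open which groups occur without the extra factor. The question has been
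answered for divisible groups, through work of Contessa, Mott and Nichols
\cite{CMN99} and of Oman \cite{O16}. Dicker \cite{D68} gave a general
criterion, but it asks for a function on the group that plays the role of
$x\mapsto 1-x$, and so is not a condition on the structure of the group.
Chebolu and Lockridge \cite{CL16,CL23} conjectured that no infinite field has
an indecomposable multiplicative group, and proved this in characteristic
other than $2$ and for several further classes of fields.

We give a complete answer. Groups are written multiplicatively, and $G^n$
denotes the subgroup of $n$-th powers in $G$.

\begin{theorem}
\label{thm:main}
Let $G$ be an abelian group with torsion subgroup $T$.

\smallskip\noindent
{\rm (A)} $G$ is the multiplicative group of a field of characteristic $0$ if
and only if:
\begin{description}
\item[{\rm (A1)}] $T$ is locally cyclic and has an element of order $2$;
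\item[{\rm (A2)}] $G$ has infinite rank; and
\item[{\rm (A3)}] whenever $\ell$ is a prime and $G$ has no element of order
$\ell$, there is a prime $q$ dividing $\ell-1$ such that either $G$ has no
element of order $q$ or $G\neq G^q$.
\end{description}
{\rm (B)} $G$ is the multiplicative group of a field of characteristic $p>0$ if
and only if:
\begin{description}
\item[{\rm (B1)}] $T$ is the multiplicative group of an algebraic extension of
$\F_p$;
\item[{\rm (B2)}] the rank of $D=\bigcap_n G^{p^n}$ is zero or infinite; and
\item[{\rm (B3)}] $G/G^p$ is trivial or has the same cardinality as $G$.
\end{description}
\end{theorem}

Condition (B1) is a condition on orders of elements. It says that $T$ is
locally cyclic, has no element of order $p$, and, whenever it has an element of
order $n$, also has one of order $p^f-1$, where $f$ is the order of $p$ modulo
$n$. Indeed, this is just what is needed for the copy of $T$ in
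$\overline{\F}_p^{\,*}$, together with $0$, to be a subfield.

The plan of the proof has a parallel in computable field theory. Kalimullin, Miller
and Schoutens \cite{KMS19}, using curves from \cite{MS13}, build fields to order
by tagging transcendental elements with points on Fermat curves. Their
construction rests on two principles: adjoining one tag creates no unintended
tags elsewhere, and an element can be treated as generic until the construction
decides what it should be. Both principles have analogues here, although we use none of
the theorems of \cite{KMS19}. Our tags are roots. For instance, tagging $x$ and
$1-x$ with $q$-th roots produces the function field of the Fermat curve
$X^q+Y^q=1$. We match generic elements of the field with independent elements
of $G$, and then adjoin exactly the roots that $G$ demands.

The new difficulty is that every element must eventually be tagged, including
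the elements created by earlier tags. We therefore need to know that these are
again generic, in the sense that they generate a free direct factor of the
multiplicative group. Section \ref{sec:necessary} explains the obstructions.
Section \ref{sec:free} proves the required freeness, and Section \ref{sec:tags}
shows that tags do not interfere. The field is built in Section
\ref{sec:build}, and Section \ref{sec:examples} gives examples.

We write $K^*$ for the multiplicative group of $K$, $\mu_n$ for the $n$-th
roots of unity, $T_q$ for the $q$-primary part of $T$, and $y^{\sigma-1}$ for
$\sigma(y)/y$. The \emph{rank} of $G$ is the dimension of $G\otimes\Q$. A
subgroup $H$ is \emph{saturated} if $G/H$ is torsion-free, and
\emph{$p$-saturated} if $G/H$ has no element of order $p$. The
\emph{saturation} of $H$ consists of the elements having a positive power in
$H$. The letter $p$ always denotes the characteristic, and conditions such as
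``prime to $p$'' and ``$p$-saturated'' are vacuous in characteristic $0$.

We use the following standard facts. Over a principal ideal domain, submodules
of free modules are free, and so is the union of a continuous well-ordered
chain that starts at $0$ and has free successive quotients. A countable
torsion-free group is free if its subgroups of finite rank are finitely
generated (Pontryagin's criterion; see \cite{F70}). If $\kt/k$ is Galois with
group $A$, and $q\neq p$ is a prime with $\mu_q\subseteq\kt$, then Hilbert's
Theorem 90 gives
\begin{equation}
\label{eq:kummer}
(k^*\cap\kt^{*q})/k^{*q}\;\cong\;H^1(A,\mu_q).
\end{equation}
If $A$ is abelian, then $\tau-1$ annihilates $H^1(A,M)$ for every $\tau\in A$
and every discrete $A$-module $M$ (Sah's lemma).

\section{Obstructions to Realizing a Group}
\label{sec:necessary}

\begin{proposition}
\label{prop:necessary}
The conditions in Theorem \ref{thm:main} are necessary.
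\end{proposition}
\begin{proof}
Let $G=K^*$, and suppose first that $K$ has characteristic $0$. Finite
subgroups of $K^*$ are cyclic and $\Q^*\subseteq K^*$, which gives (A1) and
(A2). If $\mu_\ell\not\subseteq K$, then $K(\mu_\ell)/K$ is cyclic, of degree
greater than $1$ and dividing $\ell-1$. So $K$ has a cyclic extension of some
prime degree $q$ dividing $\ell-1$. If $\mu_q\subseteq K$, this extension is
generated by a $q$-th root, and then $G\neq G^q$. This is (A3).

Now let $K$ have characteristic $p>0$. Then $T\cup\{0\}$ is the algebraic
closure of $\F_p$ in $K$, giving (B1). The set $D\cup\{0\}=\bigcap_nK^{p^n}$ is
a subfield. Either it is algebraic over $\F_p$, or it contains a copy of
$\F_p(x)$, whose multiplicative group has infinite rank. This gives (B2).
Finally, suppose that $x\in K$ is not a $p$-th power. If
$x+c^p=(x+d^p)e^p$, then $x(1-e^p)$ is a $p$-th power, so $e=1$ and $c=d$. Thus
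the elements $x+c^p$, for $c\in K$, are distinct modulo $G^p$. Since $K$ is
infinite in this case, (B3) follows.
\qed\end{proof}

\section{Free Quotients of Multiplicative Groups}
\label{sec:free}

In this section $\Lambda$ is either $\Z$ or $\Z[1/p]$. In the second case all
fields are assumed perfect of characteristic $p$, so that their multiplicative
groups are $\Lambda$-modules. ``Free'' means free over $\Lambda$. A
\emph{$p'$-extension} is a Galois extension whose finite subextensions have
degree prime to $p$. For fields $E\subseteq M$, let
$$ Q(M/E)=M^*/\{y\in M^*: y^n\in E\text{ for some }n\geq 1\}. $$
This module is torsion-free, and $Q(M/E)\subseteq Q(M'/E)$ when
$M\subseteq M'$.

\begin{definition}
A field $E$ is \emph{good} if it contains all the roots of unity in its
algebraic closure, and $Q(M/E)$ is free for every finite $p'$-extension $M$ of
$E$.
\end{definition}

\begin{lemma}
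\label{lemma:delta}
Let $M/L$ be a finite Galois extension with group $\Gamma$, and let $y\in M^*$.
\begin{enumerate}
\item If $\sigma\in\Gamma$ fixes some positive power of $y^{\sigma-1}$, then
$y^{\sigma-1}$ is a root of unity.
\item The class of $y$ in $Q(M/L)$ is trivial if and only if every
$y^{\sigma-1}$ is a root of unity.
\item For each subfield $E\subseteq L$, the map
$y\mapsto(y^{\sigma-1})_{\sigma\in\Gamma}$ embeds $Q(M/L)$ in a finite direct
product of copies of $Q(M/E)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The norm of $y^{\sigma-1}$ under $\la\sigma\ra$ is $1$, while the norm of an
element fixed by $\sigma$ is a positive power of that element. This proves (1).
For (2), note that $y^n\in L$ just if $(y^{\sigma-1})^n=1$ for all $\sigma$.
Part (3) follows from (1) and (2).
\qed\end{proof}

The next proposition lets us adjoin roots repeatedly. Arguments combining
Kummer theory with Pontryagin's criterion go back to \cite{I53,M72,M80}. The
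induction on degree below is what allows us to handle uncountable extensions.

\begin{proposition}
\label{prop:good}
Let $E$ be good, and let $L$ be an abelian $p'$-extension of $E$, of any
degree. Then $Q(L/E)$ is free and $L$ is good.
\end{proposition}
\begin{proof}
We use Kummer theory in the following form. Every continuous character of
$\Gal(L/E)$ with values in the roots of unity is $\tau\mapsto u^{\tau-1}$, for
some $u\in L^*$ having a positive power in $E$.

First, every finite $p'$-extension $E_1$ of a good field $E$ is good. Indeed,
if $M$ is a finite $p'$-extension of $E_1$, then its Galois closure $M'$ over
$E$ is a $p'$-extension of $E$. By Lemma \ref{lemma:delta}(3),
$Q(M/E_1)\subseteq Q(M'/E_1)$ embeds in a product of finitely many copies of
the free module $Q(M'/E)$.

Next we show that $Q(L/E)$ is free, by induction on the cardinal $[L:E]$. The
finite case holds by definition. Otherwise, write $L$ as the union of a
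continuous chain of fields $L_\beta$, with $L_0=E$, each $L_{\beta+1}/L_\beta$
finite, and each $[L_\beta:E]<[L:E]$. We claim that the surjection
$$ Q(L_{\beta+1}/E)\longrightarrow Q(L_{\beta+1}/L_\beta) $$
has kernel $Q(L_\beta/E)$. Suppose $y\in L_{\beta+1}^*$ has a positive power in
$L_\beta$. Then $\sigma\mapsto y^{\sigma-1}$ is a character of
$\Gal(L_{\beta+1}/L_\beta)$. It extends to a continuous character of the
abelian group $\Gal(L_{\beta+1}/E)$, which is represented by some
$u\in L_{\beta+1}^*$ with a positive power in $E$. Then $y/u\in L_\beta$,
proving the claim. By Lemma \ref{lemma:delta}(3) and the inductive hypothesis
for $L_{\beta+1}$, the module $Q(L_{\beta+1}/L_\beta)$ is free. So the chain of
modules $Q(L_\beta/E)$ has free successive quotients, and its union $Q(L/E)$ is
free.

Finally, let $M$ be a finite $p'$-extension of $L$. After replacing $E$ by a
finite extension within $L$, we may write $M=LE'$, where $E'$ is a finite
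$p'$-extension of $E$ and $E'\cap L=E$. Both $E$ and $E'$ are good, and
$\Gal(M/E')\cong\Gal(L/E)$. If $y\in M^*$ has a positive power in $E'$, then the
character $\tau\mapsto y^{\tau-1}$ of $\Gal(M/E')$ is represented by some
$u\in L^*$ with a positive power in $E$, and $y/u\in E'$. Hence the sequence
$$ 1\to Q(E'/E)\to Q(M/E)\to Q(M/E')\to 1 $$
is exact. The first term is free because $E$ is good, and the last by the
preceding paragraph applied to $E'$. So $Q(M/E)$ is free, and therefore so is
$Q(M/L)$, by Lemma \ref{lemma:delta}(3).
\qed\end{proof}

We now supply the good fields from which the construction will start. The
freeness in part (1) below is known (see \cite{I53,M80}); we include the short
proof. As usual, $\Qab$ is the field generated over $\Q$ by all roots of unity.

\begin{lemma}
\label{lemma:base}
\begin{enumerate}
\item If $M$ is a finite extension of $\Qab$, then $M^*$ is free modulo
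torsion. The field $\Qab$ is good, with $\Lambda=\Z$.
\item If $k$ is separably closed, then $k(x)$ is good, with $\Lambda=\Z$.
\item If $k$ is algebraically closed of characteristic $p>0$, then the perfect
closure of $k(x)$ is good, with $\Lambda=\Z[1/p]$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $\mu$ be the group of all roots of unity. Given a subgroup of
$M^*$ of finite rank, choose a number field $F$ with $M=F(\mu)$ that contains a
positive power of each of its elements. Let $A=\Gal(M/F)$, and let $w$ be the
number of roots of unity in $F$. Each $\tau\in A$ acts on $\mu$ as a unit of
$\widehat{\Z}$, and the elements $\tau-1$ generate the ideal $w\widehat{\Z}$.
By Sah's lemma, $w$ annihilates $H^1(A,\mu)$. Applying this to the cocycle
$\tau\mapsto y^{\tau-1}$, we get $y^w\in\mu F^*$ for each $y$ in our subgroup.
Since $F^*$ is free modulo torsion, the subgroup is finitely generated modulo
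torsion. By Pontryagin's criterion, $M^*/\mu$ is free. When $M/\Qab$ is Galois,
Lemma \ref{lemma:delta}(2) embeds $Q(M/\Qab)$ in a finite product of copies of
$M^*/\mu$.

For (2), let $M$ be a finite Galois extension of $k(x)$, and send $y$ to the
tuple of divisors of the elements $y^{\sigma-1}$. If these divisors vanish,
then each $y^{\sigma-1}$ is algebraic over $k$, hence purely inseparable over
$k$ and fixed by $\sigma$. By Lemma \ref{lemma:delta}, we have embedded
$Q(M/k(x))$ in a free group. The proof of (3) is the same, using divisors with
coefficients in $\Z[1/p]$.
\qed\end{proof}

For imperfect fields we need one more example. It will be used when an element
of $G$ is a $p$-adic limit of elements that have already been placed in the
field.

\begin{lemma}
\label{lemma:tower}
Let $k$ have characteristic $p>0$, and let $a_0,a_1,\ldots\in k^*$. Suppose
that no finite extension of $k$ contains nonzero elements
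$\rho_0,\rho_1,\ldots$ with $\rho_m=a_m\rho_{m+1}^p$ for all $m$. Let
$E=\bigcup_m k(w_m)$, where $w_0$ is transcendental over $k$ and
$w_m=a_mw_{m+1}^p$. Then, with $\Lambda=\Z$:
\begin{enumerate}
\item the quotient of $E^*$ by the subgroup generated by $k^*$ and the $w_m$ is
free;
\item the field $\ks E$ is good.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k_1$ be $k$ or $\ks$, and let $v$ be a nontrivial valuation of $k_1E$,
trivial on $k_1$, with $v(w_0)=0$. We claim that its value group is cyclic. Let
$\rho_m\neq0$ be the residue of $w_m$, so that $k_1(w_m)$ has residue field
$k_1(\rho_m)$. If these residue fields were all equal, then each $\rho_m$ would
be both separable and purely inseparable over $k(\rho_0)$. It would then lie in
$k(\rho_0)$, contrary to hypothesis. So $\rho_{m+1}\notin k_1(\rho_m)$ for some
$m$. Then also $\rho_{m+2}\notin k_1(\rho_{m+1})$, since otherwise
$$ \rho_{m+1}=a_{m+1}\rho_{m+2}^p\in k_1(\rho_{m+1}^p)=k_1(\rho_m). $$
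Thus, from $m$ on, every step of the tower has residue degree $p$ and leaves
the value group unchanged. This proves the claim.

The tower is purely inseparable, so for $k_1=k$ these valuations correspond to
the closed points of the $w_0$-line other than $0$ and $\infty$. They map $E^*$
into a direct sum of infinite cyclic groups. An element of $k(w_m)$ lies in the
kernel just if it is a constant times a power of $w_m$. This proves (1).

For (2), write $E_s=\ks E$, and let $M/E_s$ be Galois with group $\Gamma$ of
order $n$ prime to $p$. Let $M_0$ be the separable closure of $\ks(w_0)$ in
$M$, and let $C$ be the smooth projective curve over $\kbar$ with function
field $\kbar M_0$. Then $C$ is a $\Gamma$-cover of the $w_0$-line, and $M$ lies
in the perfect closure of $\kbar(C)$. Extend the order of vanishing $v_P$ at
each $P\in C$ to this perfect closure. Let $S$ be the set of points of $C$
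above $0$ and $\infty$. By the claim, and since $M/E_s$ is finite, $v_P(M^*)$
is cyclic for every $P\notin S$. Therefore
$$ y\longmapsto\big(v_P(y^{\sigma-1})\big)_{\sigma\in\Gamma,\;P\notin S} $$
maps $Q(M/E_s)$ into a free group. It remains to show that the kernel $N$ is
free.

For $P\notin S$, let $U_P$ be the group of those $u\in M^*$ whose divisor is
supported in $S$ and which satisfy $u(P)=1$. We show that $U_P$ is free of
finite rank. If $1\neq u\in U_P$, write $u=z^{p^t}$, where $t\in\Z$ and
$z\in\kbar(C)$ is not a $p$-th power in $\kbar(C)$. The differential $dz/z$ is
nonzero, and its poles are simple and lie in $S$. So it has at most $2g-2+|S|$
zeros, where $g$ is the genus of $C$. Hence
$$ 0<v_P(u-1)=p^t\,v_P(z-1)\leq p^t\,(2g-1+|S|). $$
Since $v_P(M^*)$ is cyclic, this gives a lower bound $t\geq-t_0$ independent of
$u$. So the divisor of $u$ lies in $p^{-t_0}\Z^S$. That divisor determines $u$,
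because $u(P)=1$, and so $U_P$ embeds in $p^{-t_0}\Z^S$.

Only finitely many pairs $(P,\sigma)$ have $P\notin S$,
$1\neq\sigma\in\Gamma$ and $\sigma P=P$. For such a pair, and for $y$
representing an element of $N$, the $\la\sigma\ra$-conjugates of
$y^{\sigma-1}$ have product $1$ and all take the same value at $P$. Hence
$(y^n)^{\sigma-1}\in U_P$. This defines a homomorphism from $N$ to a finite
product of groups $U_P$, and we finish by showing that it is injective.

Suppose the class of $y$ is in the kernel. Then $z=y^n$ is fixed by the normal
subgroup $I$ generated by the stabilizers of the points outside $S$. The curve
$C/I$ is a tame cover of the $w_0$-line, unramified outside $0$ and $\infty$.
By the Riemann--Hurwitz formula, it has just one point above each of $0$ and
$\infty$. For each $\sigma\in\Gamma$, the function $z^{\sigma-1}$ is fixed by
$I$ and has divisor supported in $S$. So some positive power of it is a
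constant times a power of $w_0$, and is fixed by $\sigma$. By Lemma
\ref{lemma:delta}, the class of $z$ in $Q(M/E_s)$ is trivial, and hence so is
the class of $y$.
\qed\end{proof}

\section{Tags That Do Not Interfere}
\label{sec:tags}

From now on we fix a group $G$ satisfying the conditions in part (A) or part
(B) of Theorem \ref{thm:main}. If $G=T$, then (B1) already gives the required
field, so we assume $G\neq T$. Then $\kappa=|G|$ is infinite. There are three
cases, and in each we fix a ring $\Lambda$ and a vector space $W$.
\begin{center}
\begin{tabular}{l@{\qquad}l@{\qquad}l@{\qquad}l}
Case I: & characteristic $0$ & $\Lambda=\Z$ & $W=G\otimes\Q$\\
Case II: & characteristic $p$, $G=G^p$ & $\Lambda=\Z[1/p]$ & $W=G\otimes\Q$\\
Case III: & characteristic $p$, $G\neq G^p$ & $\Lambda=\Z$ & $W=G/G^p$
\end{tabular}
\end{center}
Since $T$ is countable, conditions (A2), (B2) and (B3), respectively, give
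$\dim W=\kappa$. In Cases II and III, $G$ has no element of order $p$. In
particular, $G$ is always a $\Lambda$-module.

For $X\subseteq G$, let $\spn(X)$ be the subspace of $W$ spanned by the image
of $X$. A set $B\subseteq G$ is \emph{independent over $X$} if its members are
linearly independent in $W/\spn(X)$. If $H$ is $p$-saturated, then each element
of its saturation has order prime to $p$ modulo $H$, so the saturation has the
same span as $H$.

\begin{definition}
A \emph{$G$-field} is a field $E$ of the given characteristic, perfect in Case
II, together with an embedding of $E^*$ in $G$ whose image is $p$-saturated and
contains $T$. We treat the embedding as an inclusion, and extensions of
$G$-fields must respect it. A $G$-field $E$ is \emph{complete} if $E^*$ is
saturated in $G$.
\end{definition}

Our aim is a $G$-field with $E^*=G$. The first lemma says how generic elements
are given their places in $G$.

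\begin{lemma}
\label{lemma:assign}
Let $H\supseteq T$ be a $p$-saturated $\Lambda$-submodule of $G$, and let $B$
be independent over $H$. Then $B$ is a basis of the $\Lambda$-module $F$ that
it generates, $H\cap F=1$, and $H\times F$ is $p$-saturated.
\end{lemma}
\begin{proof}
In Cases I and II the first two assertions are immediate. In Case II the last
holds because $H\times F$ is $p$-divisible and $G$ has no element of order $p$.
In Case III, suppose $\prod_b b^{n_b}\in HG^p$. By independence, $p$ divides
every $n_b$. If $\prod_b b^{n_b}\in H$, it follows that
$\prod_b b^{n_b/p}\in H$, and by descent every $n_b$ is $0$. If
$y^p\in H\prod_b b^{n_b}$, it follows that $y\prod_b b^{-n_b/p}$ has its $p$-th
power in $H$, and so lies in $H$.
\qed\end{proof}

Now we adjoin the roots that $G$ demands. The danger is that doing so might
create other roots, or new roots of unity. We guard against this with an
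auxiliary extension of a subfield.

\begin{definition}
\label{defn:guard}
A \emph{guard} for a $G$-field $E$ is a Galois extension $\kt/k$, with
$k\subseteq E$ and $\kt$ in a fixed algebraic closure of $E$, such that:
\begin{description}
\item[{\rm (G1)}] $\kt$ contains all the roots of unity in that algebraic
closure;
\item[{\rm (G2)}] $E$ and $\kt$ are linearly disjoint over $k$; and
\item[{\rm (G3)}] $k^*\cap\kt^{*q}\cap G^q\subseteq k^{*q}$ for every prime
$q\neq p$.
\end{description}
\end{definition}

Notice that (G3) is automatic when $k^*$ is saturated in $G$. The following
lemma plays the role that the non-covering property of Fermat curves plays in
\cite{KMS19}. It is a variant of Kneser's theorem on radical extensions
\cite{K75} and of the cogalois theory of \cite{GH86}, and we prove it in the
form that we need.

\begin{lemma}
\label{lemma:tags}
Let $E$ be a $G$-field with guard $\kt/k$, and let $H$ be the saturation of
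$E^*$ in $G$. Then the identity on $E^*$ extends to an embedding of $H$ in the
multiplicative group of an algebraic extension $L=E(H)$, such that $L$ and
$\kt$ are linearly disjoint over $k$ and $L^*/H$ is torsion-free.
\end{lemma}
\begin{proof}
Consider subgroups $H'$ with $E^*\subseteq H'\subseteq H$, together with
embeddings of $H'$ in the algebraic closure of $E$, extending the identity,
such that $L'=E(H')$ is linearly disjoint from $\kt$ over $k$ and $L'^*/H'$ is
torsion-free. The group $E^*$ is one such, and Zorn's lemma gives a maximal
one. Suppose $H'\neq H$. Choose $h\in H\setminus H'$ and a prime $q$ with
$a=h^q\in H'$. We have $q\neq p$, since $E^*$ is $p$-saturated.

The element $a$ is not a $q$-th power in $L'$. For if $a=b^q$ with
$b\in L'^*$, then $b\in H'$ by torsion-freeness, so $h/b\in T\subseteq H'$ and
$h\in H'$.

Nor is $a$ a $q$-th power in $L'\kt$. Suppose it were. We have
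$\Gal(L'\kt/L')=\Gal(\kt/k)$, so applying (\ref{eq:kummer}) to both extensions
gives $a=cb^q$ with $c\in k^*\cap\kt^{*q}$ and $b\in L'^*$. Again $b\in H'$, so
$c=(h/b)^q$ in $G$. By (G3), $c\in k^{*q}$, which makes $a$ a $q$-th power in
$L'$.

Therefore $X^q-a$ is irreducible over $L'\kt$. Let $\theta$ be a root and
$L''=L'(\theta)$. Then $L''$ is linearly disjoint from $L'\kt$ over $L'$, and
hence from $\kt$ over $k$. Since $\theta$ has order $q$ modulo $L'^*$, sending
$h$ to $\theta$ embeds $H''=\la H',h\ra$ in $L''^*$, and $H''\cap L'^*=H'$.

It remains to see that $L''^*/H''$ is torsion-free. Let $y\in L''^*$ have a
positive power in $H''$, and hence one in $H'$. Let $\tau$ generate
$\Gal(L''\kt/L'\kt)$. Then $y^{\tau-1}$ is a root of unity. By (G1) it is fixed
by $\tau$, and as $\tau^q=1$, it lies in $\mu_q$. So
$y^{\tau-1}=(\theta^j)^{\tau-1}$ for some $j$, and
$$ y\theta^{-j}\in L''\cap L'\kt=L'. $$
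This element has a positive power in $H'$, so it lies in $H'$. Thus
$y\in H''$. We have contradicted the maximality of $H'$.
\qed\end{proof}

Alternating the last two lemmas closes off any suitable $G$-field.

\begin{proposition}
\label{prop:close}
Let $E$ be a $G$-field with a guard $\kt/k$ such that $E\kt$ is good. Let
$B\subseteq G$ have cardinality $\kappa$ and be independent over $E^*$. Then
$E$ extends to a complete $G$-field $K$ with
$\spn(K^*)\subseteq\spn(E^*\cup B)$.
\end{proposition}
\begin{proof}
Partition $B$ into sets $B_0,B_1,\ldots$ of cardinality $\kappa$. We build
$G$-fields $E=E_0\subseteq E_1\subseteq\cdots$, algebraic over $E$, such that
$\kt/k$ is a guard for $E_n$, the field $E_n\kt$ is good, and
$$ \spn(E_n^*)\subseteq\spn(E^*\cup B_0\cup\cdots\cup B_{n-1}). $$

Given $E_n$, let $H_n$ be the saturation of $E_n^*$, and let $L=E_n(H_n)$ be
given by Lemma \ref{lemma:tags}. The elements of $H_n$ have order prime to $p$
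modulo $E_n^*$, so $L\kt$ is an abelian $p'$-extension of $E_n\kt$. By
Proposition \ref{prop:good}, $L\kt$ is good and $Q(L\kt/E_n\kt)$ is free. Since
$L^*/H_n$ is torsion-free, it equals $Q(L/E_n)$. Linear disjointness gives
$L\cap E_n\kt=E_n$, so $Q(L/E_n)$ embeds in $Q(L\kt/E_n\kt)$ and is free as
well.

Hence $L^*=H_n\times F$, with $F$ a free $\Lambda$-module of rank at most
$\kappa$. The set $B_n$ is independent over $H_n$. Map a basis of $F$
injectively into $B_n$. By Lemma \ref{lemma:assign}, this makes $L$ into a
$G$-field $E_{n+1}$ extending $E_n$, and it has the required properties.

Let $K=\bigcup_nE_n$. Since $E_n^*\subseteq H_n\subseteq E_{n+1}^*$, the group
$K^*=\bigcup_nH_n$ is saturated.
\qed\end{proof}

\section{Building the Field}
\label{sec:build}

In characteristic $0$ we must first place the rational numbers in $G$ without
forcing unwanted roots of unity into the field. For example, if $G$ has no
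element of order $3$, then $-3$ must not become a square. This is where (A3) is
used.

\begin{lemma}
\label{lemma:start}
In Case I there is a complete $G$-field $k_0$ with
$\dim W/\spn(k_0^*)=\kappa$.
\end{lemma}
\begin{proof}
Define $\sigma=(\sigma_\ell)\in\prod_\ell\Z_\ell^*=\Gal(\Qab/\Q)$ as follows.
\begin{itemize}
\item If $T_\ell$ is infinite, let $\sigma_\ell=1$.
\item If $T_\ell$ has order $\ell^n$ with $n\geq1$, let
$\sigma_\ell=1+\ell^n$.
\item If $T_\ell$ is trivial, let $\sigma_\ell$ have order $q$, for a prime $q$
dividing $\ell-1$ as in (A3).
\end{itemize}
Let $k$ be the fixed field of $\sigma$, so that $A=\Gal(\Qab/k)$ is
topologically generated by $\sigma$. The group of roots of unity in $k$ is
isomorphic to $T$, and we identify the two. By Lemma \ref{lemma:base}(1),
$k^*=T\times F$, where $F$ is free with a basis $b_1,b_2,\ldots$. We will embed
$k^*$ in $G$, over $T$, so that $\Qab/k$ is a guard for $k$. Only (G3) needs
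attention.

For each prime $q$, let $C_q=(k^*\cap(\Qab)^{*q})/k^{*q}\cong H^1(A,\mu_q)$. A
cocycle is determined by its value at $\sigma$, so $C_q$ has order $1$ or $q$.
Condition (G3) asks that a representative of a generator of $C_q$, if
$C_q\neq1$, should not lie in $G^q$. There are several possibilities.
\begin{itemize}
\item If $T_q$ is trivial, then $\sigma$ acts nontrivially on $\mu_q$, and
$C_q=1$ by Sah's lemma.
\item If $T_q$ is finite and nontrivial, then a generator of $T_q$ is a $q$-th
power neither in $k$ nor in $G$. It generates $C_q$, so (G3) holds at $q$ for
every embedding.
\item If $T_q$ is infinite and $G=G^q$, then by construction $A$ has order
prime to $q$, and $C_q=1$.
\end{itemize}
This leaves the set $\Pi$ of primes $q$ for which $T_q$ is infinite,
$G\neq G^q$ and $C_q\neq1$. For $q\in\Pi$ the group $T$ is $q$-divisible, so
$C_q$ is generated by an element $c_q=\prod_ib_i^{m_{q,i}}$ with
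$0\leq m_{q,i}<q$. Let $n(q)$ be the largest $i$ with $m_{q,i}\neq0$.

For each $n$, only finitely many $q\in\Pi$ have $n(q)=n$. Indeed, such a $c_q$
lies in the number field $k'=\Q(b_1,\ldots,b_n)$. If $\mu_q\not\subseteq k'$,
then $H^1(\Gal(\Qab/k'),\mu_q)=0$ by Sah's lemma, and (\ref{eq:kummer}) would
make $c_q$ a $q$-th power in $k'\subseteq k$. So $\mu_q\subseteq k'$, and this
holds for only finitely many $q$.

We now choose the images $g_n\in G$ of the $b_n$ recursively, along with spare
elements $e_n\in G$, keeping $g_1,e_1,g_2,e_2,\ldots$ linearly independent in
$W$. Suppose that $g_i$ and $e_i$ are chosen for $i<n$. For each $q\in\Pi$ with
$n(q)=n$, we have $G/G^q\neq1$ and $m_{q,n}$ is prime to $q$. So some choice of
the class of $g_n$ modulo $G^q$ ensures that
$\prod_{i\leq n}g_i^{m_{q,i}}\notin G^q$. By the Chinese Remainder Theorem,
these finitely many requirements hold throughout some coset of a subgroup
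$G^N$, with $N\geq1$. Since $G$ has infinite rank, this coset contains an
element $g_n$ independent of the earlier choices. Then choose any $e_n$
independent of those and of $g_n$.

Now $k$ is a $G$-field with guard $\Qab/k$, and $\Qab$ is good. Moreover
$W/\spn(k^*)$ has dimension $\kappa$: the elements $e_n$ ensure this if
$\kappa$ is countable, and otherwise it is clear. Take a set of cardinality
$\kappa$ independent over $k^*$, and split it into two parts of cardinality
$\kappa$. Applying Proposition \ref{prop:close} with one of the parts gives
$k_0$.
\qed\end{proof}

Next we bring one more element of $G$ into a complete $G$-field, as a new
transcendental.

\begin{lemma}
\label{lemma:step}
Let $k$ be a complete $G$-field, with $D\subseteq k^*$ in Case III. Let
$g\in G\setminus k^*$, and let $B$ have cardinality $\kappa$ and be independent
over $k^*$. Then $k$ extends to a complete $G$-field $K$ with $g\in K^*$ and
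$\spn(K^*)\subseteq\spn(k^*\cup B\cup\{g'\})$ for some $g'\in G$.
\end{lemma}
\begin{proof}
Since $k^*$ is saturated, $g$ has infinite order modulo $k^*$. We define a
$p$-saturated $\Lambda$-submodule $H$ of $G$ containing $k^*$ and $g$, and a
field $E\supseteq k$ such that $E^*=H\times F$ with $F$ free. Moreover, $E$
will be linearly disjoint from $\ks$ over $k$, and $\ks E$ will be good.

In Case I, let $H=k^*\times\la g\ra$ and $E=k(x)$, identifying $g$ with $x$. In
Case II, let $H=k^*\times g^{\Z[1/p]}$, and let $E$ be the perfect closure of
$k(x)$, again identifying $g$ with $x$. In both cases the monic irreducible
polynomials other than $x$ form a basis of $F$, and Lemma \ref{lemma:base}
shows that $\ks E$ is good.

In Case III, let $H$ consist of those $y\in G$ with
$y^{p^n}\in k^*\times\la g\ra$ for some $n$. Then $H/k^*$ is isomorphic to $\Z$
or to $\Z[1/p]$. If it is cyclic, take $E=k(x)$ as before, identifying $x$ with
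a representative of a generator. Otherwise, $H$ is generated by $k^*$ and
elements $w_0=g,w_1,w_2,\ldots$ satisfying $w_m=a_mw_{m+1}^p$, with
$a_m\in k^*$. We check the hypothesis of Lemma \ref{lemma:tower}. Suppose that
an extension $k'/k$ of finite degree $d$ contains nonzero elements with
$\rho_m=a_m\rho_{m+1}^p$ for all $m$. Taking norms to $k$, we find that the
elements $u_m=w_m^d/N_{k'/k}(\rho_m)$ of $G$ satisfy $u_m=u_{m+1}^p$. So
$u_0\in D\subseteq k^*$ and $g^d\in k^*$, which is impossible. We may therefore
take $E$ to be the field of Lemma \ref{lemma:tower}, identifying $H$ with the
subgroup of $E^*$ generated by $k^*$ and the $w_m$. In every case $E$ is a
union of purely transcendental extensions of $k$, and so is linearly disjoint
from $\ks$.

In every case, too, $\spn(H)=\spn(k^*\cup\{g'\})$ for some $g'\in H$. (In the
last case $H\subseteq k^*G^p$, and we can take $g'=1$.) After removing at most
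one element, $B$ is independent over $H$. Split it into two sets $B'$ and $B''$
of cardinality $\kappa$, and map a basis of $F$ injectively into $B'$. By Lemma
\ref{lemma:assign}, $E$ becomes a $G$-field. Since $k^*$ is saturated, $\ks/k$
is a guard for $E$. Now apply Proposition \ref{prop:close} with $B''$.
\qed\end{proof}

\begin{proof}[of Theorem \ref{thm:main}]
Necessity is Proposition \ref{prop:necessary}. For sufficiency, we treat Cases
I and II before Case III. In each case we start from a complete $G$-field $k_0$
with $\dim W/\spn(k_0^*)=\kappa$. In Case I this is given by Lemma
\ref{lemma:start}. In Case II we take the algebraic extension of $\F_p$ with
$k_0^*=T$, given by (B1).

In Case III, since $G$ has no element of order $p$, the subgroup $D$ is
$p$-divisible and saturated, and it contains $T$. By (B2), either $D=T$ or $D$
has infinite rank. So by (B1), or by Case II applied to $D$, there is a field
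$k_0$ of characteristic $p$ with $k_0^*=D$. Here $\spn(k_0^*)=0$.

Choose disjoint sets $B_\alpha\subseteq G$, for $\alpha<\kappa$, each of
cardinality $\kappa$, whose union is independent over $k_0^*$. List $G$ as
$\{g_\alpha:\alpha<\kappa\}$. We build an increasing chain of complete
$G$-fields $k_\alpha$, and an increasing chain of sets $Y_\alpha\subseteq G$
with $|Y_\alpha|\leq|\alpha|$, such that $g_\alpha\in k_{\alpha+1}^*$ and
$$ \spn(k_\alpha^*)\subseteq
\spn\Big(k_0^*\cup Y_\alpha\cup\bigcup_{\beta<\alpha}B_\beta\Big). $$
At limit stages we take unions. At a successor stage, nothing needs to be done
if $g_\alpha\in k_\alpha^*$. Otherwise, since $|Y_\alpha|<\kappa$, the
displayed inclusion shows that $B_\alpha$ has a subset of cardinality $\kappa$
that is independent over $k_\alpha^*$. Apply Lemma \ref{lemma:step} to this
subset and $g_\alpha$ to get $k_{\alpha+1}$, and put the element $g'$ into
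$Y_{\alpha+1}$.

The union of the chain is a field of the required characteristic whose
multiplicative group is $G$.
\qed\end{proof}

\section{Examples of Multiplicative Groups}
\label{sec:examples}

When $G\neq G^2$, condition (A3) holds automatically, with $q=2$. So for groups
of infinite rank the free factor in May's theorem is usually unnecessary, and a
single copy of $\Z$ always suffices.

\begin{corollary}
\label{cor:May}
Let $G$ have infinite rank, and suppose that its torsion subgroup is locally
cyclic and has an element of order $2$. Then $G\times\Z$ is the multiplicative
group of a field of characteristic $0$, and so is $G$ itself if $G\neq G^2$. In
particular, $\Z/2\Z\times A$ is such a group for every torsion-free abelian
group $A$ of infinite rank.
\qed\end{corollary}

The extra factor cannot always be dropped in characteristic $0$. The product of
the Pr\"ufer $2$-group with a rational vector space of infinite dimension
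violates (A3) at $\ell=3$.

A field with torsion-free multiplicative group must have characteristic $2$,
and for $p=2$ the trivial group satisfies (B1). This gives the following
criterion.

\begin{corollary}
\label{cor:tf}
A torsion-free abelian group $G$ is the multiplicative group of a field if and
only if $\bigcap_nG^{2^n}$ is trivial or has infinite rank, and $G/G^2$ is
trivial or has the same cardinality as $G$.
\qed\end{corollary}

Thus the Baer--Specker group $\prod_{n\in\omega}\Z$ is the multiplicative group
of a field, while the additive group of $2$-adic integers is not. For the other
primes the answer is different, and this settles the conjecture of
\cite{CL16,CL23}.

\begin{corollary}
\label{cor:indec}
For each odd prime $\ell$, the additive group $\Z_\ell$ of $\ell$-adic integers
is the multiplicative group of a perfect field of characteristic $2$. There are
infinite fields, both countable and uncountable, whose multiplicative groups
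are indecomposable.
\end{corollary}
\begin{proof}
Let $A$ be any saturated subgroup of $\Z_\ell$ of infinite rank, for instance
$\Z_\ell$ itself or the saturation of a countably infinite independent set.
Then $A$ is $2$-divisible, so by Corollary \ref{cor:tf} it is the
multiplicative group of a field, necessarily perfect of characteristic $2$.
Writing $A$ additively, $A/\ell A$ embeds in $\Z_\ell/\ell\Z_\ell$. Hence in
any direct decomposition $A=A_1\oplus A_2$, one of the summands is
$\ell$-divisible. Since $\Z_\ell$ has no nonzero $\ell$-divisible subgroup,
that summand is $0$.
\qed\end{proof}

For a countable group, being the multiplicative group of a field is on its face
a $\Sigma^1_1$ property, since it asserts the existence of an addition. The
conditions in Theorem \ref{thm:main} show that it is in fact arithmetical. Our
construction makes noneffective choices, however, and we do not know which
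computable groups are the multiplicative groups of computable fields.

\end{document}
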